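\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\conj}{\overline}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
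\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\title{On ball quotients with prescribed irregularity and large injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a closed complex hyperbolic manifold of complex dimension $n \ge 2$. Hodge theory forces the first Betti number $b_1(X) = 2q(X)$ to be even. We show that there is no other restriction, even when the injectivity radius is large: for all $n \ge 2$ and $q \ge 0$ there is a tower of closed complex hyperbolic $n$-manifolds of irregularity exactly $q$ whose injectivity radii tend to infinity. In particular, there are ball quotients of Albanese dimension one in every dimension. The main step is to prove that every closed congruence ball quotient manifold of simplest type has a tower of congruence covers in which the injectivity radius tends to infinity and $b_1$ stays constant.
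\end{abstract}

\section{Introduction}\label{sec:intro}

A basic problem about the quotients of the unit ball $\bbB^n \subset \bbC^n$ by torsion-free cocompact lattices in $\PU(n,1)$ is to decide which numerical invariants they can have. The volume determines their Chern numbers, but it does not determine the irregularity $q = b_1/2$. Our main result finds the possible irregularities in every dimension.

\begin{thm}\label{thm:main}
For every $n \ge 2$ and $q \ge 0$, there is a tower of finite \'etale covers
\[
X_1 \leftarrow X_2 \leftarrow X_3 \leftarrow \cdots
\]
of closed $n$-dimensional ball quotient manifolds such that $q(X_j) = q$ for all $j$ and the injectivity radius of $X_j$ tends to infinity. For fixed $n$, all of these manifolds can be taken in one commensurability class.
\end{thm}

The case $q = 0$ is the complex hyperbolic version of a question of Cooper, who asked for hyperbolic rational homology $3$-spheres of large injectivity radius; see \cite{CD, BE} for the solution. Ball quotients with $q = 0$ and large injectivity radius are provided by the vanishing theorems of Rapoport--Zink \cite{RZ} and Clozel \cite{Clozel} for congruence lattices defined by division algebras.

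Much less was known about prescribing a positive value of $q$. The arithmetic lattices of \emph{simplest type}, which are those defined by hermitian forms over CM fields, have congruence subgroups with $q > 0$ by a theorem of Kazhdan \cite{Kazhdan}. However, this does not give the value of $q$, and the usual way of increasing the injectivity radius, by passing to principal congruence subgroups, also increases $q$ (see \cite{Marshall} for the rate when $n = 2$). Cartwright and Steger found a surface with $q = 1$ \cite{CS}. Stover proved that all its finite abelian covers have $q = 1$ \cite{Stover}, and Vidussi proved this for certain cyclic covers \cite{Vidussi}, but abelian covers have bounded injectivity radius. To our knowledge, no example with $q = 1$ was known in any dimension $n \ge 3$, and no tower as in Theorem \ref{thm:main} was known for any $n \ge 2$ and $q \ge 1$.

Our examples are congruence lattices of simplest type (see \S \ref{ssec:lattices} for our conventions). The towers come from the following general result.

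\begin{thm}\label{thm:tower}
Let $\Gam < \PU(n,1)$, $n \ge 2$, be a cocompact congruence lattice of simplest type. If $n = 2$, assume that $\Gam$ is torsion-free. Then for every integer $k \ge 1$ there are torsion-free congruence subgroups $\Gam \supseteq \Gam_1 \supseteq \Gam_2 \supseteq \cdots$ such that
\[
b_1(\Gam_j) = k\, b_1(\Gam)
\]
for all $j$ and the injectivity radius of $\bbB^n / \Gam_j$ tends to infinity.
\end{thm}

This reduces Theorem \ref{thm:main} to finding lattices with $b_1 = 0$ and $b_1 = 2$.

\begin{thm}\label{thm:base}
Let $n \ge 2$.
\begin{enumerate}
\item Every commensurability class of cocompact lattices of simplest type in $\PU(n,1)$ contains a torsion-free congruence lattice with $b_1 = 0$.
\item There is a cocompact congruence lattice of simplest type in $\PU(n,1)$, defined by a hermitian form over $\bbQ(\sqrt{-7}, \sqrt{-11})$, with $b_1 = 2$. For $n = 2$ it can be taken to be torsion-free.
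\end{enumerate}
\end{thm}

The proofs rest on the description of the first cohomology of congruence lattices by Weil representations. This is due to Gelbart--Rogawski \cite{GR} for $n = 2$ and to Bergeron--Millson--Moeglin \cite{BMM} and Liu \cite{Liu} in general, and we use Liu's multiplicity formula. It turns $b_1$ into a count of fixed vectors. We show that, at an inert prime, a certain subgroup of order $p(p^2 - 1)$ in $\SU_{n+1}(\bbF_p)$ fixes no more vectors than the whole group. The corresponding cover therefore has no new first cohomology. On the other hand, this subgroup is small enough that, for well-chosen $p$, no short closed geodesic lifts to the cover.

The case $q = 1$ has the following consequences.

\begin{cor}\label{cor:Alb}
In every dimension $n \ge 2$ there are closed ball quotient manifolds of arbitrarily large injectivity radius whose Albanese variety is an elliptic curve.
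\end{cor}

\begin{cor}\label{cor:CS}
For every $q \ge 1$, the Cartwright--Steger surface has finite \'etale covers of irregularity $q$ and arbitrarily large injectivity radius.
\end{cor}

Finally, we mention two precedents for our local calculations. Dimitrov and Ramakrishnan \cite{DR} studied the irregularity of congruence ball quotient surfaces by finding fixed vectors in the relevant local representations. Also, Lemma \ref{lem:inert} below is an instance of the relation between depth zero and finite field theta correspondences developed by Pan \cite{Pan} from the lattice models of Waldspurger \cite{Waldspurger}. We include a direct proof of the case we need.

\section{Preliminaries}\label{sec:prelims}

\subsection{Congruence lattices of simplest type}\label{ssec:lattices}

Let $F \neq \bbQ$ be a totally real field with finite adeles $\bbA_f$, and let $E$ be a totally imaginary quadratic extension of $F$. Let $(V, h)$ be a hermitian space over $E$ of dimension $m = n + 1 \ge 3$ that has signature $(n,1)$ at one real place $\tau_1$ of $F$ and is positive definite at the others. Set $G = \SU(V)$. For a compact open subgroup $K$ of $G(\bbA_f)$, let $\Gam_K$ be the image of $G(F) \cap K$ in $\PU(n,1)$. The groups $\Gam_K$ are the \emph{cocompact congruence lattices of simplest type}.

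Choose an $\calO_E$-lattice $L \subset V$ preserved by $K$, and let $G_{L,v}$ be the stabilizer of $L_v$ in $G(F_v)$. We say that $K$ is \emph{unramified} at $v$ if $v$ is unramified in $E$, the lattice $L_v$ is self-dual, and $G_{L,v}$ is a direct factor of $K$. This holds for all but finitely many $v$.

We reserve the word \emph{inert} for a finite place $v$ of $F$ such that $E_v / F_v$ is an unramified field extension and the residue field of $F_v$ is $\bbF_p$ for a prime $p \ge 5$. Such places will be found as follows. Let $\Omega \subset \bbC$ be a finite Galois extension of $\bbQ$, with a fixed embedding $E \subset \Omega$. By the Chebotarev density theorem, infinitely many primes $\frakP$ of $\Omega$ have complex conjugation as their Frobenius element over $\bbQ$. Complex conjugation is trivial on $F$ and nontrivial on $E$, so almost every such $\frakP$ lies over an inert place of $F$. If $\Omega$ contains the $r^{th}$ roots of unity, then moreover $p \equiv -1 \pmod r$.

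\subsection{Weil representations and the first Betti number}\label{ssec:Weil}

See \cite{MVW} and \cite[App.\ D]{Liu} for the background to this section. Write $E^1$ for the norm one torus of $E/F$, which is the center of $\U(V)$, and set
\[
\calC = E^1(F) \backslash E^1(\bbA_f), \qquad \calE = \{ e \in E^\times : \conj{e} = -e \} / \Nm_{E/F}(E^\times).
\]
The group $\calC$ is profinite. Each $e \in \calE$ determines a CM type $\Phi_e$, consisting of the complex embeddings under which $e$ has negative imaginary part.

Consider the Hecke characters $\mu$ of $E$ that restrict on the ideles of $F$ to the quadratic character of $E/F$ and have \emph{weight one}, meaning that every archimedean component is $(z/|z|)^{\pm 1}$. These signs determine a CM type $\Phi_\mu$, which we normalize as in \cite[\S 4.1]{Liu}. Every CM type occurs, since a character of a closed subgroup of the idele class group extends to the whole group.

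Fix the standard additive character of the adeles of $F$. At each place $v$, the symplectic form $\Tr_{E/F}(e\, h)$ on $V_v$ has a Weil representation, and $\mu_v$ lifts $\U(V_v)$ to the metaplectic group. We obtain a representation $\om(\mu_v, e)$ of $\U(V_v)$, which depends only on $\mu_v$ and the class of $e$ modulo local norms. For a character $\chi$ of $\calC$, let $\om(\mu_v, e, \chi_v)$ be its maximal quotient with central character $\chi_v$, and let $\om(\mu, e, \chi)$ be the restricted tensor product of these quotients over the finite places. Finally, for a compact open subgroup $\wt{K}$ of $\U(V)(\bbA_f)$, we have the Shimura variety
\[
\Sh_{\wt{K}} = \U(V)(F) \backslash \big( \bbB^n \times \U(V)(\bbA_f) / \wt{K} \big).
\]

\begin{prop}[Prop.\ 4.13 and Lem.\ D.2 of \cite{Liu}]\label{prop:Liu}
There is an isomorphism of $\U(V)(\bbA_f)$-modules
\begin{equation}\label{eq:Liu}
\varinjlim_{\wt{K}} H^1(\Sh_{\wt{K}}, \bbC) \cong \bigoplus_{e \in \calE}\ \bigoplus_{\Phi_\mu = \Phi_e}\ \bigoplus_{\chi}\ \om(\mu, e, \chi),
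\end{equation}
where $\mu$ is as above and $\chi$ runs over the characters of $\calC$. When $\Phi_\mu = \Phi_e$ and $\tau$ is a real place, the subspace of $\om(\mu_\tau, e)$ fixed by the center is the trivial representation if $\tau \neq \tau_1$. For $\tau = \tau_1$ it is one of the two irreducible unitary representations with nonzero first cohomology.
\end{prop}

In \cite{Liu} the sum is indexed by $\mu$, $\chi$, and a collection of classes at the finite places that is represented by some global $e$ with $\Phi_e = \Phi_\mu$. This agrees with our indexing by the Hasse norm theorem.

We need a version of \eqref{eq:Liu} for a single component. For each $e \in \calE$ fix one $\mu$ with $\Phi_\mu = \Phi_e$. Let $Z_v$ be the maximal compact subgroup of $E^1(F_v)$, and let $Z$ be the product of the $Z_v$ over the finite places. Then $Z \cap E^1(F)$ is the group $W_E$ of roots of unity in $E$, and the image of $Z$ has finite index $h^1$ in $\calC$. We define a representation $R_{e,v}$ of $G_{L,v} \times Z_v$ as follows.

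If $v$ does not split in $E$, set $R_{e,v} = \om(\mu_v, e)$. If $v$ splits, identify $\U(V_v)$ with $\GL_m(F_v)$ so that $G_{L,v} \subseteq \SL_m(\calO_v)$. Then $\om(\mu_v, e)$ is the natural unitary action on Schwartz functions on $F_v^m$, twisted by a unitary character of the determinant. In particular, $t \in Z_v = \calO_v^\times$ acts by
\begin{equation}\label{eq:center}
(t \cdot f)(x) = \rho_v(t) f(t x)
\end{equation}
for some character $\rho_v$. Integration over the center identifies $\om(\mu_v, e, \chi_v)$ with a space of homogeneous functions on $F_v^m \smallsetminus \{0\}$. We let $R_{e,v}$ be the space of locally constant functions on the primitive vectors of $\calO_v^m$, with $Z_v$ acting by \eqref{eq:center}.

In both cases, the restriction of $\om(\mu_v, e, \chi_v)$ to $G_{L,v}$ is the $\chi_v|_{Z_v}$-eigenspace of $R_{e,v}$. Let $R_e$ be the restricted tensor product of the $R_{e,v}$.

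\begin{prop}\label{prop:b1}
For every compact open subgroup $K$ of $G(\bbA_f)$ preserving $L$,
\begin{equation}\label{eq:b1}
b_1(\Gam_K) = h^1 \sum_{e \in \calE} \dim R_e^{K \times W_E}.
\end{equation}
\end{prop}

\begin{proof}
Let $M$ be the sum of the $\om(\mu, e, \chi)$ over all $e$ and $\chi$, where $\mu$ is our fixed choice for $e$. By Hilbert's Theorem 90, the characters with the same CM type as $\mu$ are the characters $x \mapsto \mu(x) \eta(x / \conj{x})$, one for each character $\eta$ of $\calC$. This change of $\mu$ twists the Weil representation by $\eta \circ \det$. The right side of \eqref{eq:Liu} is therefore $M \otimes C^\infty(\calC)$, where $\U(V)(\bbA_f)$ acts on the second factor through the determinant.

Multiplying $K$ by a small open normal subgroup of the stabilizer of $L$ in $\U(V)(\bbA_f)$, we obtain $\wt{K}$ with $\wt{K} \cap G(\bbA_f) = K$ and $\det(\wt{K}) \cap E^1(F) = \{1\}$. Let $c$ be the index of $\det(\wt{K})$ in $\calC$. As a $\wt{K}$-module, $C^\infty(\calC)$ is a sum of $c$ copies of $C^\infty(\wt{K} / K)$. Thus $b_1(\Sh_{\wt{K}}) = c \dim M^K$.

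By strong approximation, $\Sh_{\wt{K}}$ has $c$ components, one of which is $\bbB^n / \Gam_K$. The Galois action on the components of the canonical model over $E$ is given by the map $x \mapsto (x / \conj{x})^{\pm 1}$ from the finite ideles of $E$ onto $\calC$. Hence the components are all Galois conjugate and have the same Betti numbers, so $b_1(\Gam_K) = \dim M^K$. Since each character of $Z / W_E$ has exactly $h^1$ extensions to $\calC$, this is \eqref{eq:b1}.
\end{proof}

To use \eqref{eq:b1} for an exact count, we must know how $-1 \in W_E$ acts. The Weil representation at $v$ has a \emph{parity operator} $P_v$, given by $f(x) \mapsto f(-x)$ in any Schr\"odinger or lattice model. It does not depend on the model, since it commutes with the standard intertwining integrals. It acts on $R_{e,v}$, by the same formula when $v$ splits. We call its $+1$ and $-1$ eigenvectors \emph{even} and \emph{odd}.

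\begin{lem}\label{lem:parity}
The element $-1 \in W_E$ acts on $R_e$ as $-\bigotimes_{v < \infty} P_v$.
\end{lem}

\begin{proof}
At every place, $-1 \in \U(V_v)$ acts as a scalar multiple of $P_v$, because the two operators induce the same automorphism of the Heisenberg group. Both $-1 \in \U(V)(F)$ and the product of all the $P_v$ preserve the theta distribution, so the product of these scalars over all places is $1$. It remains to see that their product over the real places is $-1$. For this we compute $P_\tau$ on the subspace fixed by the center, which is described in Proposition \ref{prop:Liu}.

In the Fock model, $P_\tau$ acts by $(-1)^d$ on polynomials of degree $d$. For $\tau \neq \tau_1$, the eigenspaces of the center are the spaces of homogeneous polynomials in $m$ variables. Only the constants form a line, so $P_\tau = 1$ there. At $\tau_1$ we have variables $z_1, \dots, z_n, z'$, and the eigenspaces are defined by $\deg_z - \deg_{z'} = j$ for $j \in \bbZ$. The smallest representation of $\SU(n)$ in the $j^{th}$ eigenspace is the space of polynomials of degree $\max(j, 0)$ in the $z_i$. For the two representations with nonzero first cohomology it has dimension $n$ \cite[\S VI.4]{BW}. Thus $j = 1$ and $P_{\tau_1} = -1$ there.
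\end{proof}

\subsection{Finite unitary groups}\label{ssec:finite}

Let $p \ge 5$ be prime, let $\U_1 \subset \bbF_{p^2}^\times$ be the subgroup of order $p + 1$, and let $\conj{V}$ be a nondegenerate hermitian space of dimension $b$ over $\bbF_{p^2}$. G\'erardin \cite{Gerardin} showed that the Weil representation of $\Sp_{2b}(\bbF_p)$ restricts on $\U(\conj{V})$ to a quadratic twist of a representation $\calW(\conj{V})$ with character
\begin{equation}\label{eq:character}
g \longmapsto (-1)^b (-p)^{\dim \ker(g - 1)}.
\end{equation}
In particular, $\calW$ takes orthogonal sums to tensor products.

When $b \ge 2$, choose a basis in which $x_1, x_2$ is a hyperbolic pair and $x_3, \dots, x_b$ is an orthogonal basis for its orthogonal complement. Let $T$ be the group of order $p$ consisting of the unitary transvections in the direction $x_1$. When $b \ge 3$, define
\begin{equation}\label{eq:H}
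\conj{H} = T \cdot \left\{ \diag(s, s^{-p}, s^{p-1}, 1, \dots, 1) : s \in \bbF_{p^2}^\times \right\} \subset \SU(\conj{V}).
\end{equation}
This is a group, since the diagonal matrices normalize $T$.

\begin{lem}\label{lem:finite}
The following hold.
\begin{enumerate}
\item If $b = 1$, then $\calW(\conj{V})$ is the sum of the $p$ nontrivial characters of $\U_1$.
\item If $b = 2$, then $\calW(\conj{V})^T$ is a line, and every $\diag(s, s^{-p})$ acts trivially on it.
\item If $b \ge 3$, then $\calW(\conj{V})^{\conj{H}} = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $b = 1$, the character \eqref{eq:character} is $p$ at the identity and $-1$ elsewhere, which gives \emph{1}. For $b = 2$, its average over $T$ is $(p^2 - p(p-1))/p = 1$. If $s \neq 1$, then no element of the coset $\diag(s, s^{-p})\, T$ has eigenvalue $1$, so the average over this coset is also $1$. This gives \emph{2}.

For $b \ge 3$, it follows that $\calW(\conj{V})^T$ is the tensor product of this line with the representations attached to $x_3, \dots, x_b$. The diagonal matrix in \eqref{eq:H} acts only on the factor attached to $x_3$, through $s^{p-1}$. As $s^{p-1}$ runs over all of $\U_1$, there is no fixed vector by \emph{1}.
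\end{proof}

\subsection{Fixed vectors at inert places}\label{ssec:inert}

Let $v$ be inert. Choose a uniformizer $\varpi$ of $F_v$, a unit $\de \in E_v$ with $\conj{\de} = -\de$, and an additive character $\psi$ of $F_v$ that is trivial on $\calO_v$ but not on $\varpi^{-1} \calO_v$. There are two local classes for $e$. As representations of $G(F_v)$, the two possibilities for $R_{e,v}$ are the Weil representations $\om_a$, $a \in \{1, \varpi\}$, attached to $\psi$ and the symplectic forms
\[
\langle x, y \rangle = \Tr(\de\, a\, h(x,y)).
\]
They do not depend on $\mu_v$. Indeed, $G(F_v)$ is perfect, so it has a unique lift to the metaplectic group, and this lift lies in the metaplectic double cover.

Suppose that the dual $L_v^\#$ of $L_v$ for $h$ satisfies $\varpi L_v^\# \subseteq L_v \subseteq L_v^\#$. Then
\[
\conj{V}_1 = L_v^\# / L_v \qquad \textrm{and} \qquad \conj{V}_\varpi = L_v / \varpi L_v^\#
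\]
are nondegenerate hermitian spaces over $\bbF_{p^2}$. The group $G_{L,v}$ maps onto the determinant one subgroup of $\U(\conj{V}_\varpi) \times \U(\conj{V}_1)$, and the kernel $G_{L,v}^+$ is a pro-$p$ group.

\begin{lem}\label{lem:inert}
The space of $G_{L,v}^+$-fixed vectors in $\om_a$ is isomorphic as a representation of $G_{L,v}$ to $\theta \otimes \calW(\conj{V}_a)$, for a character $\theta$ with $\theta^2 = 1$. The parity operator acts on it as $(-1)^b$ times the action of $-1 \in \U(\conj{V}_a)$ on $\calW(\conj{V}_a)$, where $b = \dim \conj{V}_a$.
\end{lem}

\begin{proof}
Set $\Lam = L_v$ if $a = 1$ and $\Lam = L_v^\#$ if $a = \varpi$. The dual $\Lam^*$ of $\Lam$ for the symplectic form is $L_v^\#$ or $\varpi^{-1} L_v$, respectively. Thus $\varpi \Lam^* \subseteq \Lam \subseteq \Lam^*$ and $\Lam^* / \Lam \cong \conj{V}_a$. Choose a self-dual $\calO_v$-lattice $A$ between $\Lam$ and $\Lam^*$. The lattice model of $\om_a$ consists of the compactly supported functions on $V_v$ with
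\begin{equation}\label{eq:lattice}
f(w + x) = \psi\big( \tfrac{1}{2} \langle w, x \rangle \big) f(w) \qquad (x \in A).
\end{equation}
The formula $f \mapsto f \circ g^{-1}$ splits the metaplectic double cover over the stabilizer of $A$ \cite[Ch.\ 2, II.8--II.10]{MVW}. Since $G_{L,v}^+$ preserves $A$ and has no character of order two, it acts by this formula.

Let $S$ be the space of functions supported on $\Lam^*$. We claim that $S$ is the space of $G_{L,v}^+$-fixed vectors. If $g$ acts trivially on $\Lam^* / \Lam$ and $w \in \Lam^*$, then $g^{-1} w - w \in \Lam$, so \eqref{eq:lattice} shows that $g$ acts trivially on $S$.

Conversely, let $f$ be fixed and $w \notin \Lam^*$. Take an orthogonal basis $y_1, \dots, y_m$ of $\Lam$, so each $h_i = a\, h(y_i, y_i)$ has valuation $0$ or $1$. Write $w = \sum w_i y_i$ and $c_i = h_i w_i \conj{w}_i$. Notice that $w_i y_i \in \Lam$ exactly when $\ord(c_i) \ge 0$, and $w_i y_i \in \Lam^*$ exactly when $\ord(c_i) \ge -1$. Therefore the least of these valuations is $\ord(c_i) = -r$ for some $i$ and some $r \ge 2$.

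We may assume that $\ord(c_j) > -r$ for some $j$. This is automatic by parity unless $h_1, \dots, h_m$ all have the same valuation. In that case $\Lam / \varpi \Lam$ is a nondegenerate hermitian space after rescaling the form, and the image there of a primitive multiple of $w$ lies in a nondegenerate plane. Choose the basis so that $y_1, y_2$ reduce to a basis for that plane, and take $j = 3$.

For $y \in \varpi^{r-1} \calO_v$, set $t = (1 + \de y)/(1 - \de y)$. Let $g$ multiply $y_i$ by $t$, multiply $y_j$ by $t^{-1}$, and fix the other basis vectors. Then $g \in G_{L,v}^+$, and $g w - w \in \Lam$ because $2(r-1) - r \ge 0$. Moreover,
\[
\langle w, g w - w \rangle = \pm \de (t - \conj{t}) (c_i - c_j) = \pm \frac{4 \de^2 y}{1 - \de^2 y^2} (c_i - c_j).
\]
As $y$ varies, this takes every value in $\varpi^{-1} \calO_v / \calO_v$. Since $f(g w) = f(w)$, \eqref{eq:lattice} gives $f(w) = 0$, which proves the claim.

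Now, $S$ is the space fixed by the subgroup $\Lam$ of the Heisenberg group, and it is the irreducible representation of the finite Heisenberg group of $\Lam^* / \Lam$. Let $J$ be the stabilizer of $\Lam$ in the symplectic group. Its preimage in the double cover then acts on $S$ by a character $\theta_0$ times the Weil representation of $\Sp(\Lam^* / \Lam)$. Elements of $J$ that are trivial on $\Lam^* / \Lam$ have lifts acting trivially on $S$, as we saw above. Hence $\theta_0^2$ factors through the perfect group $\Sp(\Lam^* / \Lam)$, so it is trivial. Restricting to $G_{L,v}$ gives the first statement.

Finally, the parity operator on $S$ is a scalar multiple of the action of $-1$. Its trace is $1$, since $A$ is the only coset in $\Lam^* / A$ preserved by negation, whereas $-1$ has trace $(-1)^b$ on $\calW(\conj{V}_a)$.
\end{proof}

When $L_v$ is self-dual, let $H_v \subset G_{L,v}$ be the preimage of the subgroup $\conj{H}$ of $\SU(L_v / \varpi L_v)$ defined in \eqref{eq:H}.

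\begin{lem}\label{lem:nojump}
Suppose that $v$ is inert and $L_v$ is self-dual.
\begin{enumerate}
\item The groups $H_v$ and $G_{L,v}$ fix the same vectors in $\om_a$. These form an even line if $a = 1$, and they are zero if $a = \varpi$.
\item There is a compact open subgroup of $G(F_v)$ that fixes no nonzero vector in either $\om_1$ or $\om_\varpi$.
\end{enumerate}
\end{lem}

\begin{proof}
Here $\conj{V}_1 = 0$ and $\dim \conj{V}_\varpi = m \ge 3$. The character $\theta$ in Lemma \ref{lem:inert} is trivial because $\SU_m(\bbF_p)$ is perfect. Thus \emph{1.}\ follows from Lemmas \ref{lem:finite} and \ref{lem:inert}.

For \emph{2.}, let $L' \subset L_v$ be the preimage of the orthogonal complement of $x_1$, and let $K'$ be its stabilizer in $G(F_v)$. Then $K'$ contains $H_v$. It does not preserve $L_v$, since $L_v / L'$ is a line in the hermitian plane $(L')^\# / L'$, on which $K'$ acts through a group containing $\SU_2(\bbF_p)$. By \emph{1.}, a vector fixed by $K'$ lies in $\om_1$, and in the lattice model it is a multiple of the characteristic function of $L_v$. The Heisenberg operator of $w \in V_v$ translates supports by $w$, so it preserves the line spanned by this function exactly when $w \in L_v$. Any element of $G(F_v)$ preserving the line therefore preserves $L_v$, and so $K'$ has no nonzero fixed vector.
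\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:base}}\label{sec:proofs}

We keep the notation of \S \ref{sec:prelims} and begin with the construction of towers.

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Write $\Gam = \Gam_K$. We shrink $K$ in three steps, each time at places where the current group is unramified.

\medskip

\noindent\emph{Step 1: Removing torsion.} This is only needed for $n \ge 3$, so $m \ge 4$. Let $D$ be a common multiple of the orders of the torsion elements of $\GL_m(E)$. Choose an inert place $v$ over a prime $p \nmid D$, and set $N = p^2 - 1$. The parameter $s$ in \eqref{eq:H} gives a homomorphism
\[
\al_v : H_v \to \bbF_{p^2}^\times \cong \bbZ / N
\]
whose kernel is a pro-$p$ group. Next choose an inert place $u \neq v$ over a prime $\ell \equiv -1 \pmod{ND}$. Let $H_u'$ be the preimage in $G_{L,u}$ of the determinant one elements of
\[
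T \cdot \left\{ \diag(s, s^{-\ell}, z_3, z_4, 1, \dots, 1) : s \in \bbF_{\ell^2}^\times,\ z_3, z_4 \in \U_1 \right\}.
\]
The class of $z_4$ modulo $N^{th}$ powers in $\U_1$ defines a surjection $\al_u : H_u' \to \bbZ / N$ that is trivial on $H_u$. It is also trivial on elements of order dividing $D$, because $ND$ divides $|\U_1| = \ell + 1$. Define $K'$ by replacing the factor $G_{L,v} \times G_{L,u}$ of $K$ with
\[
\left\{ (g, g') \in H_v \times H_u' : \al_v(g) = \al_u(g') \right\}.
\]

If $\gam \in G(F) \cap K'$ has finite order, then $\al_v(\gam) = \al_u(\gam) = 0$. Thus $\gam$ lies in a pro-$p$ group, and $\gam = 1$ since $p \nmid D$. It follows that $\Gam_{K'}$ is torsion-free.

Now consider a vector in $R_e$ fixed by $K'$. It is fixed by $H_u$, hence by $G_{L,u}$ by Lemma \ref{lem:nojump}. Since $\al_u$ is onto, it is then fixed by $H_v$, hence by $G_{L,v}$ by the same lemma. Therefore $R_e^{K'} = R_e^K$ for all $e$, and $b_1(\Gam_{K'}) = b_1(\Gam_K)$ by \eqref{eq:b1}. From here on we can assume that $\Gam_K$ is torsion-free.

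\medskip

\noindent\emph{Step 2: Multiplying $b_1$ by $k$.} Suppose $k \ge 2$. Choose a prime $p$ that splits completely in $E$ and is congruent to $1$ modulo $(k-1)|W_E|$, and let $v$ be a place over $p$. Then $G_{L,v} = \SL_m(\bbZ_p)$. Let $B \subseteq \bbF_p^\times$ be the subgroup of index $k - 1$, and fix a nonzero $x \in \bbF_p^m$. Define $K'$ by replacing $G_{L,v}$ with the subgroup of elements whose reduction preserves the set $B x$.

This subgroup has exactly $k$ orbits on the primitive vectors of $\bbZ_p^m$. Indeed, the kernel of reduction is transitive on the lifts of any nonzero vector of $\bbF_p^m$. There are $k - 1$ orbits on the nonzero multiples of $x$, and the remaining vectors form one orbit because $m \ge 3$.

The image of $W_E$ in $\bbF_p^\times$ lies in $B$, so $W_E$ preserves each orbit. By \eqref{eq:center}, it acts through $\rho_v$ on the $k$-dimensional space of fixed vectors in $R_{e,v}$, just as it does on the line of constant functions fixed by $G_{L,v}$. Hence $R_e^{K'}$ is a sum of $k$ copies of the $W_E$-module $R_e^K$, and \eqref{eq:b1} gives $b_1(\Gam_{K'}) = k\, b_1(\Gam_K)$.

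\medskip

\noindent\emph{Step 3: Removing short geodesics.} Given $R > 0$, we will find $K' \subset K$ such that $b_1(\Gam_{K'}) = b_1(\Gam_K)$ and $\bbB^n / \Gam_{K'}$ has no closed geodesic of length at most $R$. Doing this repeatedly with $R \to \infty$ proves the theorem.

Since $\Gam_K$ is cocompact and torsion-free, its nontrivial elements are loxodromic. The loxodromic elements of $G(F) \cap K$ with translation length at most $R$ fall into finitely many conjugacy classes, with representatives $\gam_1, \dots, \gam_d$. At the place $\tau_1$, each $\gam_i$ has exactly one eigenvalue inside the unit circle and exactly one outside it, counted with multiplicity. In particular, $\gam_i$ has two simple eigenvalues different from $1$.

Embed $E$ in $\bbC$ over a real place $\tau \neq \tau_1$, and let $\Omega \subset \bbC$ be a finite Galois extension of $\bbQ$ containing $E$ and the eigenvalues of all the $\gam_i$. These eigenvalues are algebraic integers. Since $h$ is definite at $\tau$, each of them satisfies $\conj{\lam} = \lam^{-1}$. Choose a prime $\frakP$ of $\Omega$ with Frobenius element complex conjugation, lying over an inert place $v$ at which $K$ is unramified. Then
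\begin{equation}\label{eq:normone}
\lam^{p+1} \equiv 1 \pmod{\frakP}
\end{equation}
for every eigenvalue $\lam$. Discarding finitely many $\frakP$, we can also assume that reduction modulo $\frakP$ is injective on the set consisting of $1$ and all the eigenvalues. Define $K'$ by replacing $G_{L,v}$ with $H_v$. Then $b_1(\Gam_{K'}) = b_1(\Gam_K)$ by Lemma \ref{lem:nojump} and \eqref{eq:b1}.

Suppose that a conjugate of some $\gam_i$ lies in $H_v$. By \eqref{eq:H}, its eigenvalues reduce to
\[
s,\ s^{-p},\ s^{p-1},\ 1, \dots, 1
\]
for some $s$. However, \eqref{eq:normone} gives $s^{-p} = s$, so at most one entry of this list is both simple and different from $1$. This contradicts our choice of $\frakP$ and completes the proof.
\end{proof}

We now construct the lattices to which Theorem \ref{thm:tower} will be applied.

\begin{proof}[Proof of Theorem \ref{thm:base}]
For \emph{1.}, choose an inert place $v$ at which $V_v$ has a self-dual lattice. Let $K$ be the product of the subgroup from Lemma \ref{lem:nojump}.\emph{2} with a compact open subgroup away from $v$ that is small enough to make $\Gam_K$ torsion-free. Then $R_e^K = 0$ for all $e$, so $b_1(\Gam_K) = 0$.

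For \emph{2.}, take $F = \bbQ(\sqrt{77})$ and $E = \bbQ(\sqrt{-7}, \sqrt{-11})$, so $W_E = \{\pm 1\}$. The field $E$ has class number one \cite{BP}. The map $x \mapsto x / \conj{x}$ takes its class group onto the quotient of $\calC$ by the image of $Z$, so $h^1 = 1$.

Every finite place of $F$ is either split in $E$ or inert in the sense of \S \ref{ssec:lattices}. Indeed, $E = F(\sqrt{-7}) = F(\sqrt{-11})$ is unramified over $F$ at all finite places. The places over $2$ and $3$ split, since $2$ splits in $\bbQ(\sqrt{-7})$ and $3$ splits in $\bbQ(\sqrt{-11})$. A place with residue field $\bbF_{p^2}$, $p$ odd, also splits, since $-7$ is a nonzero square there.

The integers $-7$ and $-11$ are both nonsquares modulo $19$, so $19$ splits in $F$ into two inert places. Let $w$ be one of them. By class field theory there is a $d \in F^\times$ that fails to be a local norm from $E$ at exactly the two places $\tau_1$ and $w$. Let $V$ have the diagonal form $\langle 1, \dots, 1, d \rangle$. It has the required signatures. It contains a lattice $L$ that is self-dual at every $v \neq w$, and for which $L_w$ is as in \S \ref{ssec:inert} with $\dim \conj{V}_\varpi = n$ and $\dim \conj{V}_1 = 1$. Set
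\[
K = K_w \times \prod_{v \neq w} G_{L,v},
\]
where $K_w \subset G_{L,w}$ is the preimage of the following subgroup of $\U(\conj{V}_\varpi) \times \U(\conj{V}_1)$:
\begin{align*}
&\left\{ (g, \det(g)^{-1}) : \det(g) \textrm{ is a square in } \U_1 \right\} && (n \ge 3), \\
&\left\{ (s t, s^{-2}) : t \in T,\ s \in \U_1,\ s^5 = 1 \right\} && (n = 2).
\end{align*}
Here $\U_1$ is cyclic of order $20$.

We claim that the odd $K_w$-fixed vectors form a line in $\om_1$ and are zero in $\om_\varpi$. The characters $\theta$ in Lemma \ref{lem:inert} factor through $\U(\conj{V}_1)$, since $\SU_n(\bbF_{19})$ is perfect. As $\theta^2 = 1$, they are trivial on $K_w$.

First consider $\om_1$. By Lemmas \ref{lem:finite} and \ref{lem:inert}, its $G_{L,w}^+$-fixed space has one line for each nontrivial character $\lam$ of $\U_1$, and that line has parity $-\lam(-1)$. The line is fixed by $K_w$ exactly when $\lam^2 = 1$ for $n \ge 3$, and exactly when $\lam^4 = 1$ for $n = 2$. The quadratic character has $\lam(-1) = 1$, while the characters of order four have $\lam(-1) = -1$. Thus there is exactly one odd fixed line. Next consider $\om_\varpi$. If $n \ge 3$ there are no fixed vectors by Lemma \ref{lem:finite}.\emph{3}, since the image of $K_w$ contains $\SU_n(\bbF_{19})$. If $n = 2$, the fixed vectors form the line of Lemma \ref{lem:finite}.\emph{2}. This line is even, because $-1$ acts trivially on it and $b = 2$. The claim follows.

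At each finite place $v \neq w$, exactly one local class for $e$ gives a nonzero space of $G_{L,v}$-fixed vectors in $R_{e,v}$, and that space is an even line. For inert $v$ this is Lemma \ref{lem:nojump}. For split $v$ there is only one class, and the fixed vectors are the constant functions. By Lemma \ref{lem:parity}, $R_e^{K \times W_E}$ is the odd part of $R_e^K$. It therefore has dimension one if $e$ lies in one prescribed local class at every finite place, and it is zero otherwise.

At almost every place the prescribed class is that of a unit, so it is the class of $\sqrt{-7}$. Writing $e = \sqrt{-7}\, x$, we must count the $x \in F^\times / \Nm(E^\times)$ with given norm residue symbols at the finite places, almost all trivial. By class field theory, these correspond to the choices of signs at the two real places that satisfy the product formula. There are exactly two such choices, so $b_1(\Gam_K) = 2$ by \eqref{eq:b1}.

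Finally, when $n = 2$, an element of prime order in $K_w$ has order $5$ or $19$. Since $E$ is unramified at these primes, the corresponding roots of unity have degree $4$ and $18$ over $E$. They cannot be eigenvalues of an element of $\GL_3(E)$, so $\Gam_K$ is torsion-free.
\end{proof}

The remaining results now follow quickly.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:Alb}]
Let $\Gam$ be the lattice with $b_1(\Gam) = 2$ from Theorem \ref{thm:base}.\emph{2}. For $q \ge 1$, apply Theorem \ref{thm:tower} to $\Gam$ with $k = q$. For $q = 0$, apply it to the lattice in the same commensurability class given by Theorem \ref{thm:base}.\emph{1}. The corollary is the case $q = 1$, since the Albanese variety has dimension $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CS}]
The fundamental group $\Pi$ of the Cartwright--Steger surface is a congruence subgroup of the adjoint group $\PU(V)(F)$ for a hermitian space $V$ over $\bbQ(\zeta_{12})$ \cite[p.\ 90]{Hurwitz}. Its intersection $\Gam$ with the image of $G(F)$ is then a congruence lattice in the sense of \S \ref{ssec:lattices}. The cokernel of $G(F) \to \PU(V)(F)$ is abelian, so $\Gam$ defines a finite abelian cover of the surface. Every such cover has irregularity one by \cite[Thm.\ 3]{Stover}. Now apply Theorem \ref{thm:tower} to $\Gam$ with $k = q$.
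\end{proof}

\begin{rem}
The hypothesis for $n = 2$ in Theorem \ref{thm:tower} is used only to skip Step 1, where we needed a fourth coordinate to define $\al_u$. The groups $H_v$ cannot remove all torsion by themselves, since $\conj{H}$ always contains the involution $\diag(-1, -1, 1, \dots, 1)$. We do not know whether the hypothesis can be dropped.
\end{rem}

\begin{rem}
Combining Theorem \ref{thm:tower} with Kazhdan's theorem and Theorem \ref{thm:base}.\emph{1}, each cocompact commensurability class of simplest type has an integer $q_0 \ge 1$ such that every nonnegative multiple of $q_0$ is the irregularity of manifolds in the class with arbitrarily large injectivity radius. We proved that one can take $q_0 = 1$ for one class in each dimension, and we make no such claim for an arbitrary class. In fact, \eqref{eq:b1} shows that $h^1$ divides $b_1(\Gam_K)$ for every $K$.
\end{rem}

\end{document}
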